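\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\A{{\mathbf A}}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\K{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\M{{\mathcal M}}
\def\Er{{\mathcal E}}
\def\PP{{\mathcal P}}
\def\U{{\mathcal U}}
\def\ord{\operatorname{ord}}

\title{The Return Times Theorem along polynomial orbits for all $p,q>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Return Times Theorem, together with its maximal inequality,
holds along arbitrary polynomial orbits of commuting transformations, for all
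exponents $p,q>1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge1$ and let $\gamma(n)=(n,n^2,\dots,n^d)$. We write $\E_{u\in I}$, or
$\E_I$, for the average over a finite set $I$. A dyadic interval is a set of
integers $[2^kj,2^k(j+1))$ with $k\ge0$, and $I_k(x)$ is the one of length $2^k$
containing $x$.

\begin{definition}
Given $f:\Z\to\R$ and $x\in\Z$, define operators on functions $g$ on $\Z^d$ by
$$T_kg(y)=\E_{u\in I_k(x)}f(u)\,g(y+\gamma(u-x)),$$
and set
$${\bf R}_qf(x)=\sup_{\|g\|_q=1}\|\sup_{k\ge0}|T_kg|\|_{\ell^q(\Z^d)}.$$
\end{definition}

In the language of \cite{DLTT1}, \cite{DLTT2}, this is the $M_q^*$ norm of a
sequence of Weyl sums weighted by $f$.

\begin{theorem}\label{main}
For each $d\ge 1$ and all $1<p,q<\infty$ we have
$$\|{\bf R}_qf\|_{\ell^p(\Z)}\lesssim_{d,p,q}\|f\|_{\ell^p(\Z)}.$$
\end{theorem}

Together with an oscillation estimate obtained along the way, this gives the
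following ergodic theorem.

\begin{theorem}\label{ergodic}
Let $\tau$ be an invertible measure preserving transformation of a probability
space $X$, and let $f\in L^p(X)$ with $p>1$. There is a set $X_0\subseteq X$ of
full measure with the following property. Let $x\in X_0$, let $S_1,\dots,S_r$ be
commuting invertible measure preserving transformations of any probability space
$Y$, let $P_1,\dots,P_r\in\Z[n]$, and let $g\in L^q(Y)$ for some $q>1$. Then
\begin{equation}\label{averages}
\frac1N\sum_{n=1}^Nf(\tau^nx)\,g(S_1^{P_1(n)}\cdots S_r^{P_r(n)}y)
\end{equation}
converges for almost every $y\in Y$.
\end{theorem}

Two theorems of Bourgain \cite{Bo} are special cases. For $f=1$ we have his
polynomial ergodic theorem, see also \cite{MT}. For $r=1$, $P_1(n)=n$ and
$\frac1p+\frac1q\le1$ we have his Return Times Theorem. Demeter, Lacey, Tao and
Thiele \cite{DLTT1} extended the latter to $p>1$, $q\ge2$, and presented the Walsh
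model of their argument in \cite{DLTT2}. Demeter \cite{D} then reached
$\frac1p+\frac1q<\frac32$. These arguments pass through maximal multipliers with
$N$ frequencies, whose $M_q^*$ norm can be of order at least $N^{|1/2-1/q|}$, and
this limits the range. Theorem \ref{ergodic} imposes no relation between $p$ and
$q$, whatever the polynomials are. It fails for $q=1$, already for $f=1$ and the
squares \cite{BM}. Even in the linear case it fails for $p=q=1$ \cite{ABM}. We do
not address $p=1$, nor the Hilbert series studied in \cite{DLTT1}.

The closest earlier argument is the recent proof by Alves and Grafakos \cite{AG}
that the bilinear maximal function is bounded in its full range. We share its
general plan: reduce to a polynomial number of scales by means of trigonometric
approximations, and then split $f$ according to increasing densities. The second
step in \cite{AG} uses the method of Kelley and Meka \cite{KM} for convolutions of
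dense sets. When $d\ge2$ our kernels are singular. Modulo every prime the curve
$\gamma$ occupies a small fraction of the residues, and at the relevant scales the
product of the primes that matter is far too large to be fixed in advance. Handling
this for $q$ near $1$ is the main point of the paper.

Section \ref{facts} collects the tools that we need. In Section \ref{spread} we show
that, as far as averages along $\gamma$ can tell, every set is dominated by a
positive combination of pieces of residue classes with nearly the same mass. In
Section \ref{few} these majorants are summed over scales, which gives a bound near
$\ell^1$ for any polynomial number of scales. Section \ref{exceptional} shows that,
for $x$ outside a small exceptional set, the large Fourier coefficients of the
kernels change at only polynomially many scales. The two theorems are deduced in
Section \ref{last}.

\section{General facts about polynomial averages}\label{facts}

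Until Section \ref{last}, the letters $p$ and $q$ denote primes and moduli. We write
$e(t)=e^{2\pi it}$, $e_\theta(z)=e(\theta\cdot z)$ and
$\widehat K(\theta)=\sum_z K(z)e(-\theta\cdot z)$. The distance from $t$ to $\Z$ is
$\|t\|$, and $\ord\theta$ is the order of $\theta$ in $\T^d$. The positive constants
$c,C$ depend only on $d$ unless stated otherwise, and may change from line to line.

Let $U_x\in SL_d(\Z)$ be the lower triangular matrix with entries
$\binom ijx^{i-j}$, $1\le j\le i\le d$. Then $U_xU_y=U_{x+y}$ and
\begin{equation}\label{affine}
\gamma(u)=\gamma(x)+U_x\gamma(u-x).
\end{equation}
Hence in a pairing $\sum_zh(z-\gamma(u))g(z)$ we can replace $\gamma(u)$ by
$\gamma(u-x)$, if we compose $h$ with $U_x$ and $g$ with $z\mapsto U_xz+\gamma(x)$.
We call this \emph{centering at $x$}.

We quote two results. The first is Bourgain's maximal theorem \cite{Bo}, in the form
proved in \cite{MT}.

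\begin{theorem}\label{bourgain}
The operator $M_\gamma g(y)=\sup_N\E_{|n|\le N}|g(y+\gamma(n))|$ is bounded on
$\ell^s(\Z^d)$ for $1<s\le\infty$.
\end{theorem}

The second is Weyl's inequality with a standard consequence, see
\cite[Section 4]{GT}. In part (ii), the case $j=0$ follows from the others by
evaluating $P$ at one point.

\begin{lemma}\label{weyl}
Let $J\subset[-N,N]$ be an interval of $N$ integers, let
$P(n)=\sum_{j=0}^d\theta_jn^j$ be real, and let $0<\eta<1/2$.

(i) If $|\E_Je(P)|\ge\eta$, there is $1\le q\le\eta^{-C}$ with
$\|q\theta_j\|\le\eta^{-C}N^{-j}$ for $1\le j\le d$.

(ii) If $N\ge\eta^{-C}$, $t\le\eta/4$, and $\|P(n)\|\le t$ for at least $\eta N$
values $n\in J$, there is $1\le q\le\eta^{-C}$ with
$\|q\theta_j\|\le t\eta^{-C}N^{-j}$ for $0\le j\le d$.
\end{lemma}

We use the John-Nirenberg inequality in the following form.

\begin{lemma}\label{JN}
Let $(\F_i)$ be a finite increasing filtration. Assume that $0\le\xi_i\le b$, that
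$\xi_i$ is $\F_{i+1}$-measurable, and that $\E(\sum_{j\ge i}\xi_j|\F_i)\le b$ for
all $i$. Then for $t\ge1$
$$|\{\textstyle\sum_i\xi_i>tb\}|\lesssim e^{-ct}\,b^{-1}\|\sum_i\xi_i\|_1.$$
\end{lemma}

Indeed, stopping when the partial sums first exceed a given level shows that raising
the level by $3b$ at least halves the measure.

From now on $(E_k)$ denotes finitely many disjoint finite subsets of $\Z^d$, with
union $E$. Put
$$\omega_k(z)=\prod_{j=1}^d2^{-jk}(1+2^{-jk}|z_j|)^{-3},\qquad
W=\sum_k\omega_k*1_{E_k}.$$
By duality with the strong maximal function,
\begin{equation}\label{W}
\|W\|_s\lesssim_s|E|^{1/s},\qquad1\le s<\infty,
\end{equation}
and the same holds with decay exponent $2$ in place of $3$. For a family of kernels
$K=(K_k)$, let $\|K\|$ be the best constant in
$$\|\sum_kK_k*h_k\|_2\le\|K\|\,|E|^{1/2}\qquad\text{for all $(E_k)$ and }
|h_k|\le1_{E_k}.$$

\begin{lemma}\label{partial}
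If $|K_k|\le N\omega_k$ with $N\ge2$, and $|h_k|\le1_{E_k}$, then
$$\|\sup_l|\sum_{k>l}K_k*h_k|\|_2\lesssim(\|K\|\log N+N^{-1})|E|^{1/2}.$$
\end{lemma}

\begin{proof}
Let $R\sim N^3$ be a power of two, and truncate $K_k$ to $|z_j|\le R2^{jk}$. By
\eqref{W} the tails contribute $O(N^{-2})$, both to the constant that we are
estimating and to $\|K\|$. Apply the one-third trick in each coordinate and split
each $E_k$ into $2^d$ parts. We may then assume that there are nested partitions
into boxes with sides $8R2^{jk}$, such that $y+\operatorname{supp}K_k$ lies in the
$k$-th box of $y$ for all $y\in E_k$. Let $\E_k$ be the corresponding conditional
expectations. Then $|K_k*h_k|\le N'\,\E_k1_{E_k}$ with $N'=N^C$.

The function $B_k=\sum_{k'\ge k}\E_{k'}1_{E_{k'}}$ is constant on the $k$-th boxes.
With $\eta=(NN')^{-2}$ we therefore have
$$D^i:=\sum_kK_k*\big(h_k1_{\{(i-1)\eta<B_k\le i\eta\}}\big)
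=\sum_k1_{\{(i-1)\eta<B_k\le i\eta\}}\,K_k*h_k.$$
Where $B_0\le1/\eta$, each sum $\sum_{k>l}K_k*h_k$ is thus bounded by
$$\max_{i\le\eta^{-2}}|D^1+\dots+D^i|+\sup_k|K_k*h_k|+N'\min(\eta,B_0).$$
Elsewhere it is at most $N'B_0\le N'\eta B_0^2$. The inputs of the $D^i$ have
disjoint supports, so the Rademacher-Menshov argument bounds the first term in
$\ell^2$ by $C\|K\|\log N\,|E|^{1/2}$. The second is at most $\|K\||E|^{1/2}$, by
summing squares. For the remaining terms use $\|B_0\|_1=|E|$ and the dual Doob
inequality $\|B_0\|_4\lesssim|E|^{1/4}$.
\end{proof}

\section{Spread sets}\label{spread}

A \emph{class} of modulus $q$ is a coset $\C$ of $q\Z^d$, and we put $[\C]=q^{-d}$.
The following lemma is a crude multidimensional version of the arithmetic level-$d$
inequality of Green and Sawhney \cite{GS}. As in their work, it rests on
hypercontractivity for global functions \cite{KLLM}.

\begin{lemma}\label{level}
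Let $m\ge4$ be even, $Q\ge2$, and let $R\subset\Z^d$ be a box with sides at least
$Q^{Cm}$. Assume that $h:R\to[0,1]$ has average at most $\beta$ on $R\cap\C$, for
each class $\C$ of modulus at most $Q$. Then
$$F=\sum_{\ord\theta\le Q}\E_R(h\bar e_\theta)\,e_\theta
\qquad\text{satisfies}\qquad\E_RF^m\lesssim_mQ\beta^{m-1}.$$
\end{lemma}

\begin{proof}
On a finite product $\prod_p\Gamma_p$ of probability spaces, let $\E_p$ be the
average in the coordinate $p$. Put $L_\PP=\prod_{p\in\PP}(1-\E_p)$ and
$N_\rho=\prod_p(\E_p+\rho(1-\E_p))$. For small $\rho=\rho(m)>0$ we have the
inequality of \cite{KLLM}
\begin{equation}\label{hyper}
\|N_\rho\Phi\|_m^m\le\sum_\PP\E_{z_\PP}\|L_\PP\Phi(z_\PP,\cdot)\|_2^m.
\end{equation}
To see it, note that for a vector $a$ and a mean zero variable $Z$ in a Hilbert
space, Taylor's formula gives
$\E|a+\rho Z|^m\le(|a|^2+\E|Z|^2)^{m/2}+\E|Z|^m$. Apply this to one coordinate after
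another.

Let $\nu$ be the density of the image of the measure $h1_R/|R|$ on
$(\Z/Q!\,\Z)^d$. A class $\C$ of modulus $q_0\le Q$ is a translate of a subgroup
$\Gamma$ of this group. Let $F_\C$ be the projection of $\nu|_\C$ onto the
characters of $\Gamma$ of order at most $Q'=Q/q_0$. For $q_0=1$ this is $F$. Let $Y$
be the maximum of $\|F_\C\|_2$ over all these classes, with norms taken for the
uniform probability on $\C$. We claim that for each $\epsilon>0$
\begin{equation}\label{claim}
\|F_\C\|_m\lesssim_{m,\epsilon}Q^\epsilon Y.
\end{equation}

Split $\Gamma$ into its $p$-primary parts, and write $F_\C=\sum_{q\le Q'}F_q$
according to the order of the characters. If $\PP$ is a set of primes then
$$L_\PP F_\C=\sum_s\ \sum_{q\le Q'/s,\ (q,s)=1}F_{sq},$$
where $s\le Q'$ runs over the $O_\epsilon(Q^\epsilon)$ integers whose set of prime
factors is $\PP$. By M\"obius inversion, the inner sum is a combination, with
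coefficients $0,\pm1$, of the functions
$$\sum_{t'|t}\ \sum_{q\le Q'/s,\ (q,s)=1}F_{t'q},\qquad t\,|\,s.$$
Such a function depends on $z_\PP$ only modulo $t\Gamma$. On each coset $\C'$ of
$t\Gamma$ it is an orthogonal projection of $F_{\C'}$. Hence
$\|L_\PP F_\C(z_\PP,\cdot)\|_2\lesssim_\epsilon Q^\epsilon Y$ for every $z_\PP$.
Each $q\le Q$ has $o(\log Q)$ distinct prime factors. So $N_\rho^{-1}$ increases these
norms by a factor $O_{m,\epsilon}(Q^\epsilon)$, and also
$\sum_\PP\|L_\PP F_\C\|_2^2\lesssim_\epsilon Q^\epsilon Y^2$. Now \eqref{hyper} with
$\Phi=N_\rho^{-1}F_\C$ gives \eqref{claim}.

The frequencies of $F_\C^m\ge0$ have order at most $Q^m$, and its Fourier
coefficients are bounded by its mean. Since $R$ is large,
$\E_{R\cap\C}F_\C^m\le2\|F_\C\|_m^m$. For the class attaining $Y$, H\"older's
inequality gives
$$Y^2=\E_\C\,\nu F_\C\le2\,\E_{R\cap\C}\,h|F_\C|\lesssim\beta^{1-1/m}\|F_\C\|_m.$$
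Two applications of \eqref{claim}, with $\epsilon=1/(2m)$, finish the proof.
\end{proof}

The following conventions hold in the rest of this section and in Section \ref{few}.
We fix $0<\epsilon\le1$, let $\delta$ be a negative power of two, and put
$$\kappa=\delta^{-\epsilon}.$$
A \emph{parameter} is a number $\delta^{-A}$, where the integer $A\ge1$ does not
depend on $\delta$. Only finitely many parameters occur in each argument. After they
have all been chosen we choose one more, $\ell$, with a sufficiently large exponent.
No other parameter depends on $\ell$. Finally we take $\delta$ small in terms of
$d$, $\epsilon$ and all the exponents. Unless stated otherwise, dyadic intervals
have length at least $\ell^3$.

A \emph{space} is a set $\Omega=\Z^d\times S$, with $S$ countable, equipped with a
multiple of the counting measure. Operators, boxes and classes always refer to the
first variable. For a dyadic interval $I$ with left endpoint $a$, the
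\emph{$I$-cells} are the images under $U_a$ of the boxes of the standard grid with
sides $\ell|I|^{j-1}$, $1\le j\le d$. Let $\A_I$ be the operator that averages over
$I$-cells. Define also
$$w_I=\E_{u\in I}\,\delta_{\gamma(u)},\qquad
S_{x,q}h=\E_{1\le n\le\ell^2}\,h\big(\cdot+nq(\gamma(x+1)-\gamma(x))\big),$$
where $\delta_z$ is the point mass at $z$. If $\A$ averages over cells, or over the
boxes of a grid, then by Cauchy-Schwarz
\begin{equation}\label{poincare}
\|h-\A h\|_2\lesssim\sup_t\|h(\cdot+t)-h\|_2,
\end{equation}
where $t$ runs over the differences of two points in the same cell or box.

\begin{definition}
A rectangle on $I$ is a pair $(H,G)$ of finite subsets of a space, with
$|H|,|G|\le1$, together with a class $\C$, a finite union $\U$ of $I$-cells and a
number $0<\beta\le\kappa$. We require that $H\subseteq\U\cap\C$, and that $H$ has
density at least $\beta/\kappa$ in $R\cap\C$ for each cell $R\subseteq\U$. The
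modulus of the rectangle is that of $\C$. The rectangle is $M$-spread if $H$ has
density at most $\beta$ in $R\cap\C'$, for each cell $R$ and each class
$\C'\subseteq\C$ of modulus at most $M$. We put $\tilde H=\beta1_{\U\cap\C}$ and
$$\phi(u)=\int_G1_H(z-\gamma(u)),\qquad\tilde\phi(u)=\int_G\tilde H(z-\gamma(u)).$$
\end{definition}

Note that $\phi\le1$, and that $\|\beta1_\U\|_1\le2\kappa/[\C]$.

\begin{lemma}\label{majorant}
Let $Q$ be a parameter, and let $(H,G)$ be a $Q^2$-spread rectangle on $I$ of
modulus $q_0\le Q$. Then $1_H=H_0+H_1$, where $|H_0|\le\kappa\tilde H$,
$\|H_1\|_2\le3$ and
$$\|w_I*H_1\|_2\le Q^{-c},\qquad
\E_{x\in I}\|S_{x,q}H_1\|_2\le Q^{-c}\quad\text{for }q\le Q^{1/2}.$$
In particular $\E_I\phi\le\kappa\,\E_I\tilde\phi+Q^{-c}$.
\end{lemma}

\begin{proof}
After centering, the left endpoint of $I$ is $0$ and the cells are boxes. Let
$$Ph=\sum_{\ord(q_0\theta)\le Q}e_\theta\,\A_I(h\bar e_\theta).$$
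On a cell, two distinct characters from this sum have correlation at most
$Q^4/\ell$. So the self-adjoint operator $P$ has norm at most $2$. Let $\Pi$ be the
Fourier projection onto
$${\mathfrak M}=\{\theta+\eta:\ \ord\theta\le Q,\ |\eta_j|\le\ell^{-3/2}|I|^{1-j}\}.$$
A function in the range of $\Pi$ has the form $\sum e_\theta h_\theta$, and by
\eqref{poincare} each $h_\theta$ is constant on cells up to a relative error
$O(\ell^{-1/2})$ in $L^2$. Hence
$\|\Pi(1-P)\|=\|(1-P)\Pi\|\le Q^C\ell^{-1/2}$. By Lemma \ref{weyl}(i) and
$|I|\ge\ell^3$, we have $|\widehat w_I|\le Q^{-c}$ off ${\mathfrak M}$. Thus
\begin{equation}\label{minor}
\|w_I*(h-Ph)\|_2\lesssim Q^{-c}\|h\|_2.
\end{equation}

The same bound holds for $\E_{x\in I}\|S_{x,q}(h-Ph)\|_2$. Indeed, suppose that the
multiplier of $S_{x,q}$ at $\theta$ has mean square at least $2\eta$ over $x\in I$,
where $\eta=Q^{-c}$. Then
$\|q\theta\cdot(\gamma(x+1)-\gamma(x))\|\le\eta^{-1}\ell^{-2}$ for at least
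$\eta|I|$ values of $x$. The coefficient of $x^i$ in this polynomial is
$q\sum_{j>i}\binom ji\theta_j$. Apply Lemma \ref{weyl}(ii) and solve the triangular
system. We obtain $q'\le q\eta^{-C}$ with
$\|q'\theta_j\|\le\eta^{-C}\ell^{-2}|I|^{1-j}$, so $\theta\in{\mathfrak M}$ if $c$
is small.

The frequencies in $P$ form a set invariant under $q_0^{-1}\Z^d$, so $P1_H$ is
supported in $\U\cap\C$. For a cell $R$, rescale $R\cap\C$ to a box. There $P1_H$
equals, up to a factor at most $2$, the function $F$ of Lemma \ref{level} for
$h=1_H$. Let $H_0$ be the restriction of $P1_H$ to the set where
$|P1_H|\le\kappa\beta$. Then
$$\|P1_H-H_0\|_2^2\lesssim_m(\kappa\beta)^{2-m}Q\beta^{m-1}|\U\cap\C|
\le Q\kappa^{3-m},$$
which is at most $Q^{-2}$ if $m$ is large. Put $H_1=1_H-H_0$.
\end{proof}

\begin{lemma}\label{split}
Let $\alpha^{-1}$ and $M_0\le\dots\le M_n$ be parameters with $\kappa^n\alpha>1$.
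Let $H,G$ be finite sets with $|H|,|G|\le1$, and let $H$ be contained in a class
$\C_0$ of modulus at most $M_0$. Then $H$ is the disjoint union of a set $H_*$ with
$\|w_I*1_{H_*}\|_2\le\alpha^c$ and of sets $H_{i,\C}$. Here $0\le i<n$, the class
$\C\subseteq\C_0$ has modulus at most $M_i$, and $(H_{i,\C},G)$ is an
$M_{i+1}$-spread rectangle on $I$ with class $\C$.
\end{lemma}

\begin{proof}
Repeat the following in each cell $R$. Take the largest $0\le i\le n$ for which the
remaining part of $H$ has density at least $\kappa^i\alpha$ in $R\cap\C$, for some
class $\C\subseteq\C_0$ of modulus at most $M_i$. Necessarily $i<n$. Move the
remaining points of $H$ in $R\cap\C$ to $H_{i,\C}$. By the maximality of $i$ we obtain
$M_{i+1}$-spread rectangles, with $\beta=\kappa^{i+1}\alpha$. Empty ones are
discarded.

When no such $i$ exists, the remaining set $H_*$ has density less than $\alpha$ in
each cell. Use \eqref{minor} with $q_0=1$ and $Q=\alpha^{-1/(4d+4)}$, and note that
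$\|P1_{H_*}\|_2\le Q^{d+1}\alpha^{1/2}$.
\end{proof}

\section{An estimate for a small number of scales}\label{few}

\subsection{The smooth part of the curve}

In this subsection we fix $x$ and center at $x$, so that $w_{I_k(x)}$ becomes
$w_k=\E_{n\in I_k(x)-x}\,\delta_{\gamma(n)}$. Call $b$ \emph{slow} if
$\|b(\cdot+v)-b\|_2\le C\ell^{-1/2}\|b\|_2$ for each coordinate vector $v$. The form
of $U_x$ has two consequences for an interval $I$ containing $x$. Functions constant
on $I$-cells are slow. Moreover, two points of an $I$-cell differ by
$O(\ell|I|^{j-1})$ in the $j$-th coordinate.

Let $Q$ be a parameter. Let $\F_k$ and $\G_k$ be the grids of boxes with sides
$2^{jk}/Q$ and $2^{jk}Q$ respectively, all with a common but arbitrary origin. Define
$$V_kh=\E\big(w_k*\E(h|\F_k)\,\big|\,\F_k\big),\qquad
\pi_\C(z)=\E_{v\bmod q}\,1_\C(z-\gamma(v)),$$
where $q$ is the modulus of $\C$.

\begin{lemma}\label{factor}
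Write $\approx$ for equality up to $O(Q^{-c}\|b\|_2)$ in $L^2$, and let $\C$ have
modulus $q\le Q^c$. For slow $b$ we have
$$w_k*(b1_\C)\approx\pi_\C\,V_kb,\qquad V_k(b1_\C)\approx[\C]\,V_kb.$$
For arbitrary $b$ we have $V_kb\approx V_k\A_{I_k(x)}b\approx V_kS_{x,q}b$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the Fourier projection onto the box $|\theta_j|\le Q^{1/2}2^{-jk}$. Let
$w_{k,v}$ be $q$ times the part of $w_k$ with $n\equiv v\bmod q$. We claim that
\begin{equation}\label{central}
w_{k,v}*b\approx w_k*\Pi b\qquad\text{for slow }b.
\end{equation}
Frequencies with $\max_j\|\theta_j\|>\ell^{-1/4}$ may be ignored, since $b$ is slow.
At the other frequencies $\widehat w_{k,v}$ is a combination of $q$ Weyl sums. If one of
them exceeds $Q^{-2c}$, Lemma \ref{weyl}(i) gives $q'\le Q^{1/2}$ with
$q'\|\theta_j\|=\|q'\theta_j\|\le Q^{1/2}2^{-jk}$, so $\theta$ lies in the box. On
the box, $e(\theta\cdot\gamma(n))$ changes by $O(Q^{1/2}2^{-k})$ from $n$ to $n+1$,
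so $\widehat w_{k,v}=\widehat w_k+O(Q2^{-k})$. This proves \eqref{central}.

By \eqref{poincare} and duality, composing $\Pi$ on either side with
$\E(\cdot|\F_k)$, $\A_{I_k(x)}$ or $S_{x,q}$ changes it by $O(Q^{-1/2})$ in norm.
Since $\F_k$-measurable functions are slow, \eqref{central} with $q=1$ gives
$V_kb\approx w_k*\Pi b$ for all $b$. The last assertion follows. The first one
follows from \eqref{central} and
$$w_k*(b1_\C)=\E_{v\bmod q}\,1_\C(\cdot-\gamma(v))\;w_{k,v}*b.$$
For the second, expand $1_\C$ into characters, and note that $\Pi(be_\theta)\approx0$
when $b$ is slow, $q\theta=0$ and $\theta\ne0$.
\end{proof}

We next prove an inequality of Fefferman-Stein type. It is essential that its right
hand side involves the averages $V_k$ themselves, and not averages over boxes. Let
$\K$ be a set of at most $Q$ scales. Let $\partial$ be the set of points which, for
some $j$ and some $k\in\K$, lie within $3\cdot2^{jk}$ of a face of a box of $\G_k$
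in the $j$-th coordinate.

\begin{lemma}\label{FS}
Let $h_k\ge0$ for $k\in\K$, and assume that $h=\sum h_k$ satisfies $h\le1$ and
$\|h\|_1\le1$. Then
$$\sum_{k\in\K}V_kh_k\le\kappa\sup_{k\in\K}V_kh+\kappa/Q+r,\qquad
\|r\|_1\le\|h1_\partial\|_1+1/Q.$$
\end{lemma}

\begin{proof}
We may assume that $h$ vanishes on $\partial$. Then $V_k$ does not move mass between
the boxes of $\G_k$, for any of the functions to which it is applied below. Split
$\K$ into residue classes modulo $2\log_2Q$ and keep one of them. If $k^-$ is the
next smaller scale after $k$, then $\G_{k^-}$ refines $\F_k$. For the smallest $k$,
let $\G_{k^-}$ be the partition into points.

Put $Z_k=\E(h|\G_k)+1/Q$ and $N_k=V_kh+1/Q$, so that $\E(N_k|\G_k)=Z_k$. Jensen's
inequality for $t\mapsto\log(1+Qt)$ gives
$\E(\log N_k|\G_k)\ge\E(\log Z_{k^-}|\G_k)$. Hence
$$\E(1_{\{N_k<Z_k/2\}}|\G_k)\lesssim
\E\Big(\frac{N_k}{Z_k}-1-\log\frac{N_k}{Z_k}\,\Big|\,\G_k\Big)
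\le\E(\log Z_k-\log Z_{k^-}|\G_k).$$
The right hand side telescopes, so Lemma \ref{JN} applies to the functions
$1_{\{N_k<Z_k/2\}}$ with $b=C\log Q$. Each of them has integral at most $Q$, since
it vanishes unless $Z_k>2/Q$.

For dyadic $\lambda\in[1/Q,2]$ put
$\xi_k^\lambda=\min(V_kh_k,\lambda)1_{\{Z_k\le2\lambda\}}$. We have
$\E(\sum_{k'\le k}V_{k'}h_{k'}|\G_k)\le Z_k$. By stopping at the first scale with
$Z_k\le2\lambda$, we see that Lemma \ref{JN} applies to $\xi^\lambda_k$ with
$b=2\lambda$.

Take $t=\kappa^{1/2}$ in all these applications. The exceptional sets have total
measure at most $Q^Ce^{-ct}\le Q^{-2}$, and $\sum V_kh_k\le Q$ on them. At any other
point choose $\lambda$ with $\lambda/2<\sup_kN_k\le\lambda$. Then
$$\sum_kV_kh_k\le\sum_k\xi_k^\lambda+\lambda\sum_k1_{\{N_k<Z_k/2\}}
\lesssim\kappa^{1/2}\lambda\log Q.$$
It remains to sum over the residue classes.
\end{proof}

\subsection{Summing the majorants}

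The arithmetic counterpart of Lemma \ref{FS} is elementary.

\begin{lemma}\label{gcd}
Let $\C$ and $\C'$ run over the classes of modulus at most $M$ contained in a class
$\C_0$. Let $\Xi=\sum_\C a_\C1_\C$ with $a_\C\ge0$, and let
$$\lambda=\max_{\C'}\frac1{[\C']}\sum_{\C\subseteq\C'}a_\C[\C].$$
Then $\E_R\,\Xi^m\lesssim_mM\lambda^m$ for each box $R$ with sides at least $M^m$.
\end{lemma}

\begin{proof}
Let $\D\subseteq\C_0$ be a class of modulus $q$. For $t|q$ let $\D_t\supseteq\D$ be
the class of modulus $t$. If $\C$ meets $\D$, and $t$ is the greatest common divisor
of the moduli, then $\C\subseteq\D_t\subseteq\C_0$ and
$[\C\cap\D]=[\C][\D]/[\D_t]$. Hence $\sum_\C a_\C[\C\cap\D]$ is at most
$\lambda[\D]$ times the number of divisors of $q$. Expand $\Xi^m$, apply this $m$
times, and use the divisor bound. Each intersection that occurs is empty or is a
class $\D$ of modulus at most $M^m$, and so has density at most $2^d[\D]$ in $R$.
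\end{proof}

A \emph{linearization} on $I$ consists of a set $\K$ of scales with
$\ell^3\le2^k\le|I|$, disjoint finite sets $E_k\subset\Z^d$ for $k\in\K$, and a finite
set $G_0\subset\Z^d$. The counting measure is normalized so that $|E|,|G_0|\le1$. We
put
$$\psi_k(u)=\int_{G_0}1_{E_k}(z-\gamma(u))\le1.$$
Suppose that $(H,G)$ is a rectangle in $\Omega$. In the space
$\Omega'=\Omega\times\Z^d$, with the product measure, consider the sets
$$H_k'=\{(z,s,y):(z,s)\in H,\ z+y\in E_k\},\qquad
G'=\{(z,s,y):(z,s)\in G,\ z+y\in G_0\}.$$
They satisfy
\begin{equation}\label{product}
\int_{G'}1_{H_k'}(z-\gamma(u))=\phi(u)\psi_k(u).
\end{equation}

\begin{proposition}\label{key}
For each parameter $M$ there is a parameter $Q$ with the following property. Let
$(H,G)$ be a $Q^2$-spread rectangle on $I$, with class $\C_0$ of modulus at most
$M$. Then there are functions $\M_0,\Er_0\ge0$ on $I$ with
$$\sum_I\M_0\le\kappa^5\sum_I\tilde\phi,\qquad\sum_I\Er_0\le M^{-2}|I|,$$
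for which the following holds. Take $x\in I$ and a linearization with $|\K|\le M$.
For each $k\in\K$ take at most $M^{d+2}$ rectangles $(H_{k,\iota},G')$ on $I_k(x)$,
with disjoint sets $H_{k,\iota}\subseteq H_k'$, and with classes
$\C_{k,\iota}\subseteq\C_0$ of modulus at most $M$. Then
$$\sum_{k,\iota}\E_{I_k(x)}\tilde\phi_{k,\iota}\le\M_0(x)|G_0|+\Er_0(x).$$
\end{proposition}

\begin{proof}
Let $Q$ be a large power of $M$. Write $1_H=H_0+H_1$ as in Lemma \ref{majorant}, and
put
$$\Er_0(x)=M^C\Big(Q^{-c}+\sum_{q\le M}\|S_{x,q}H_1\|_2\Big).$$
This has the required sum. Center at $x$. By averaging, we can choose the origin of
the grids so that $|H\cap\partial|\lesssim M/Q$.

We write $\preceq$ for an inequality on $\Omega'$ that holds up to an error $r$ with
$\int_{G'}|r|\le\Er_0(x)$. The constant $C$ is increased finitely many times along
the way. Since $|G|,|G_0|\le1$, it is enough to bound $r$ in $L^1$, $L^2$ or
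$L^\infty$ on $\Omega'$, or on $\Omega$ if $r$ does not depend on $y$.

Write $\tilde H=b1_{\C_0}$ with $b=\beta1_\U$, and similarly
$\tilde H_{k,\iota}=b_{k,\iota}1_{\C_{k,\iota}}$. The functions $b$ and
$b_{k,\iota}$ are slow, and their $L^1$ and $L^2$ norms are at most $M^C$. Put
$$a_\C=\sum_{k,\iota:\ \C_{k,\iota}=\C}V_kb_{k,\iota}.$$
At each point $z$ define $\Xi_z$ and $\lambda(z)$ from the numbers $a_\C(z)$, as in
Lemma \ref{gcd}. Both are constant on the boxes of the finest grid $\F_k$, and
$\|\lambda\|_1\le M^C$. By Lemma \ref{factor},
$$\sum_{k,\iota}w_k*\tilde H_{k,\iota}(z)\preceq\sum_\C a_\C(z)\pi_\C(z)
=\E_{v\bmod M!}\,\Xi_z(z-\gamma(v)).$$
Now $\Xi_z\le\kappa\lambda1_{\C_0}+(\kappa\lambda)^{1-m}\Xi_z^m$ where $\lambda>0$,
and $\Xi_z=0$ where $\lambda=0$. Choose $m$ with $\kappa^{m-1}\ge Q$, and apply Lemma
\ref{gcd} on each of these boxes translated by $-\gamma(v)$. We get
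\begin{equation}\label{arith}
\sum_{k,\iota}w_k*\tilde H_{k,\iota}\preceq\kappa\lambda\,\pi_{\C_0}.
\end{equation}

To bound $\lambda$, fix a class $\C'\subseteq\C_0$ of modulus $q\le M$. The lower
density bound in the definition of a rectangle and the disjointness of the sets
$H_{k,\iota}$ give
$$\sum_{\iota:\ \C_{k,\iota}\subseteq\C'}b_{k,\iota}[\C_{k,\iota}]
\le2\kappa\,\A_{I_k(x)}(1_{H_k'}1_{\C'}).$$
We also have $\sum_k1_{H'_k}\le1_H$. Therefore Lemmas \ref{factor} and \ref{FS} give
$$\sum_{\C\subseteq\C'}a_\C[\C]\preceq2\kappa\sum_kV_k(1_{H_k'}1_{\C'})
\preceq2\kappa^2\sup_kV_k(1_H1_{\C'}).$$
The operator $S_{x,q}$ commutes with multiplication by $1_{\C'}$. So Lemma
\ref{factor} shows that
$\|V_k(H_11_{\C'})\|_2\lesssim Q^{-c}+\|S_{x,q}H_1\|_2$, and then that
$$V_k(1_H1_{\C'})\preceq\kappa V_k(b1_{\C'})\preceq\kappa[\C']\,V_kb.$$
Thus $\lambda\preceq2\kappa^3\sup_kV_kb$. Inserting this in \eqref{arith} and using
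Lemma \ref{factor} once more, we obtain
$$\sum_{k,\iota}w_k*\tilde H_{k,\iota}\preceq2\kappa^4\sup_{k\in\K}w_k*\tilde H.$$

Integrate over $G'$ and undo the centering. The desired inequality follows with
$$\M_0(x)=2\kappa^4\int_G\Big(\sup_{2^k\le|I|}w_{I_k(x)}*\tilde H-Q^{-1}\Big)_+.$$
For fixed $z$, the supremum is bounded by the dyadic maximal function of
$u\mapsto1_I(u)\tilde H(z-\gamma(u))$ at $x$, and it is at most $\kappa$. The weak
type $(1,1)$ inequality gives
$\sum_I\M_0\le2\kappa^4\log(\kappa Q)\sum_I\tilde\phi$.
\end{proof}

\subsection{The selection of rectangles}

We now remove from $f$, greedily, the rectangles on which it is unusually dense.
Decompositions by increasing density of this kind appear in \cite{AFKLM} and
\cite{AG}. Here the density is measured against the majorant $\tilde\phi$.

\begin{proposition}\label{induction}
For each $j\ge0$ and each parameter $M_0$ there is a parameter $M^*$ with the
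following property. Let $(H,G)$ be an $M^*$-spread rectangle on $I$ of modulus at
most $M_0$, and let $0\le f\le\phi$ on $I$. Then there are $\M,\Er\ge0$ on $I$ with
$$\sum_I\M\le\kappa^6\Big(j\sum_If+\kappa^{-j}\sum_I\tilde\phi\Big),\qquad
\sum_I\Er\le|I|/M_0,$$
such that for each $x\in I$ and each linearization with $|\K|\le M_0$
$$\sum_{k\in\K}\E_{I_k(x)}f\psi_k\le\M(x)|G_0|+\Er(x).$$
\end{proposition}

\begin{proof}
We use induction on $j$. Choose $\alpha$ so that the bound $\alpha^c$ in Lemma
\ref{split} is at most $M_0^{-3}$. Choose $n$, independent of $\delta$, with
$\kappa^n\alpha>1$. We define $M_0\le\dots\le M_n$ recursively, and put
$\eta_i=M_i^{-d-4}$. Say that a rectangle has type $i<n$ if it has modulus at most
$M_i$ and is $M_{i+1}$-spread.

If $j\ge1$, choose $M_{i+1}$ so large that the case $j-1$ of the proposition, with
$\eta_i^{-2}$ in place of $M_0$, applies to the rectangles of type $i$. If $j=0$, use
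Lemma \ref{majorant} to choose it so that each rectangle of type $i$, on any interval
$J$, satisfies
\begin{equation}\label{base}
\E_J\phi'\le\kappa\,\E_J\tilde\phi'+\eta_i.
\end{equation}
Finally let $M^*=Q^2$, where $Q$ is given by Proposition \ref{key} for $M=M_n$.

Go through the dyadic intervals $J\subseteq I$, from the largest to the smallest,
keeping a remainder $f_{\rm rem}$ that initially equals $f$. Suppose that some
rectangle on $J$, in any space and of some type $i$, satisfies $\phi'\le\phi$ on $J$
and
\begin{equation}\label{select}
\E_J\,f_{\rm rem}\,\phi'/\phi>\kappa^{1-j}\,\E_J\tilde\phi'+\eta_i,
\end{equation}
where $0/0=0$. Then select it, subtract $f'=1_Jf_{\rm rem}\phi'/\phi$ from
$f_{\rm rem}$, and repeat. Each step removes mass at least $\eta_n|J|$, so the process
ends on $J$. Let $f_J$ be the remainder at that moment. The remainders stay between
$0$ and $\phi$, and hence $0\le f'\le\phi'$. If $j=0$ nothing is selected, by
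\eqref{base}.

The induction hypothesis gives functions $\M',\Er'$ for each selected rectangle and
its function $f'$. We extend them by zero outside the interval of that rectangle. By
\eqref{select},
$$\sum\M'\le\kappa^6\Big((j-1)\sum f'+\kappa^{1-j}\sum_J\tilde\phi'\Big)
\le\kappa^6j\sum f'.$$
The functions $f'$ add up to at most $f\le1$. So the intervals of the selected
rectangles of type $i$ have total length at most $|I|/\eta_i$, and the corresponding
functions $\Er'$ have total sum at most $\eta_i|I|$.

Fix $x$ and a linearization, and write $I_k=I_k(x)$. On $I_k$, the function $f$ is
the sum of $f_{I_k}$ and of those $f'$ that were selected on intervals containing
$I_k$. After summation in $k$, the selected functions contribute at most the sum of
$\M'(x)|G_0|+\Er'(x)$ over the selected rectangles.

To handle $f_{I_k}$, apply Lemma \ref{split} to $(H_k',G')$ on $I_k$, with $\C_0$
the class of $(H,G)$. By \eqref{product} we get
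$$\phi\psi_k=\phi_{k,*}+\sum_\iota\phi_{k,\iota},\qquad
\E_{I_k}\phi_{k,*}\le M_0^{-3},$$
with at most $M_i^{d+1}$ rectangles of type $i$. Each of them satisfies
$\phi_{k,\iota}\le\phi$, and so fails \eqref{select} for $f_{\rm rem}=f_{I_k}$.
Therefore
$$\sum_k\E_{I_k}f_{I_k}\psi_k\le\kappa^{1-j}\sum_{k,\iota}\E_{I_k}
\tilde\phi_{k,\iota}+(n+1)M_0^{-2}.$$
By Proposition \ref{key} we can take
$$\M=\kappa^{1-j}\M_0+\sum\M',\qquad\Er=\kappa\Er_0+(n+1)M_0^{-2}+\sum\Er',$$
where the sums run over the selected rectangles. We may assume $M_n\ge\kappa M_0$.
Then $\sum_I\Er\le(2n+2)M_0^{-2}|I|\le|I|/M_0$, and the bound for $\M$ is clear.
\end{proof}

We return to the counting measure and to dyadic intervals of all lengths.

\begin{theorem}\label{fewscales}
Let $A\ge1$ be an integer, let $\delta$ be small in terms of $d,\epsilon,A$, and let
$f=1_F$ with $F\subset\Z$ finite. Outside a set of size
$O_{\epsilon,A}(|F|/\delta)$, each $x$ has the following properties. First,
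$\E_{I_k(x)}f\le\delta$ for all $k$. Second, for each set $\K$ of at most
$\delta^{-A}$ scales, all $(E_k)$ and all finite $G_0\subset\Z^d$,
$$\sum_{k\in\K}\langle1_{E_k},T_k1_{G_0}\rangle\lesssim
\delta^{1-6\epsilon}|G_0|+\delta^A(|E|+|G_0|).$$
\end{theorem}

\begin{proof}
The first property is the weak type $(1,1)$ inequality. The $k$-th term of the sum
is at most $|G_0|\,\E_{I_k(x)}f$. This takes care of the $O(\log\ell)$ scales with
$2^k<\ell^3$, and of the scales with $\E_{I_k(x)}f\le\delta^{2A}$. For the other
scales, $I_k(x)$ lies in a maximal dyadic interval $I$ with $\E_If>\delta^{2A}$.
These intervals have total length at most $\delta^{-2A}|F|$.

On each such $I$ let $H=\U$ be a very large block of cells, and let $G=H+\gamma(I)$,
$\C=\Z^d$, $\beta=1$. Normalize so that $|G|=1$. This rectangle is as spread as we
wish, and $1/2\le\phi=\tilde\phi\le1$ on $I$. Apply Proposition \ref{induction} to
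$f/2$, with $M_0=\delta^{-3A}$ and $j=\lceil2A/\epsilon\rceil$. Summing over $I$ we
get $\sum\M\lesssim_{\epsilon,A}\kappa^6|F|$ and $\sum\Er\le\delta^A|F|$. Discard the
points where $\M>\kappa^6\delta$ or $\Er>\delta^A$. At the other points the assertion
follows after centering, on dividing the counting measure by $|E|+|G_0|$.
\end{proof}

\section{Frequency estimates outside exceptional sets}\label{exceptional}

Fix a finitely supported $f:\Z\to[0,1]$ and an integer $m\ge3$. Constants may now
depend on $m$. We consider only the scales $k\le k_{\max}$, and all bounds will be
independent of $k_{\max}$. As in \cite{DLTT1} and \cite{DLTT2}, we estimate
pointwise in $x$ after removing exceptional sets.

Put $\mu_k=\E_{u\in I_k(x)}f(u)\delta_{\gamma(u-x)}$ and
$\tilde K(z)=\overline{K(-z)}$, so that $T_kg=\tilde\mu_k*g$. Let $\sigma$ run over
the negative powers of two and $1$. Take a smooth $\chi:\R\to[0,1]$, supported in
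$[1/2,2]$, with $\sum_\sigma\chi(t/\sigma)=1$ on $(0,1]$. Define
$$\chi_\sigma(z)=z\,\chi(|z|/\sigma),\qquad
\widehat{K_k^\sigma}=\chi_\sigma(\widehat\mu_k),\qquad
\nu_k^\sigma=\sum_{\sigma'\ge\sigma}K_k^{\sigma'}.$$
Finally, let $\|\theta\|_k=\max_j2^{jk}\|\theta_j\|$.

\subsection{The selection of frequencies and scales}

\begin{proposition}\label{frequencies}
Let $B\ge1$ and $\sigma\le1/2$. There is a set $X_\sigma\subset\Z$ with
$|X_\sigma|\lesssim_B\sigma\|f\|_2^2$ such that the following holds for each
$x\notin X_\sigma$. There are sets $\Theta_0\supseteq\Theta_1\supseteq\dots$ in
$\T^d$ with $|\Theta_0|\le\sigma^{-C}$, and a set of scales $\LL\ni0$ with
$|\LL|\le\sigma^{-2B-C}$, which have the properties below. Here $C$ does not depend
on $B$, and $k^\flat=\max\{l\in\LL:l\le k\}$.

(a) If $|\widehat\mu_k(\theta)|\ge\sigma/2$, then
$\|\theta-\theta'\|_k\le\sigma^{-C}$ for some $\theta'\in\Theta_k$.

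(b) If $\theta$ is a nonempty sum of at most $m$ elements of $\Theta_k$, then
$|\widehat\mu_k(\theta)-\widehat\mu_{k^\flat}(\theta)|\le\sigma^B$.

(c) $\|\sup_{l\in\LL}|\tilde K_l^\sigma*g|\|_2\lesssim_B
\sigma^{1/2}\log^2(1/\sigma)\|g\|_2$ for all $g$.
\end{proposition}

\begin{proof}
For each $\xi\in\T^d$, the numbers $c_I(\xi)=\E_{u\in I}f(u)e(-\xi\cdot\gamma(u))$
form a dyadic martingale bounded by $1$. By \eqref{affine},
$$\widehat\mu_k(U_x^{\sf T}\xi)=e(\xi\cdot\gamma(x))\,c_{I_k(x)}(\xi).$$

Go through the dyadic intervals from the largest to the smallest, starting with the
remainder $f$. As long as the remainder has correlation at least $\sigma/4$ on $I$
with some $e(\xi\cdot\gamma)$, subtract the multiple of $1_Ie(\xi\cdot\gamma)$ with
modulus $\sigma/4$ and the same argument as this correlation. Each step lowers the
squared $\ell^2$ norm by at least $\sigma^2|I|/16$. So the intervals of all the steps
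have total length $O(\sigma^{-2}\|f\|_2^2)$. Put in $X_\sigma$ the points that are
involved in more than $\sigma^{-3}$ steps.

If at most $\sigma^{-3}$ steps occur on the intervals containing $I$, let $\Xi_I$
consist of their frequencies, translated by all points of order at most
$\sigma^{-C}$. Otherwise let $\Xi_I$ be the set attached to the parent of $I$, or the
empty set if there is no parent. Put $\Theta_k=U_x^{\sf T}\Xi_{I_k(x)}$. If
$x\notin X_\sigma$, $x\in I$ and $|c_I(\xi)|\ge\sigma/2$, then
$|\E_Ie((\xi'-\xi)\cdot\gamma)|\ge\sigma^3$ for the frequency $\xi'$ of one of these
steps. Lemma \ref{weyl}(i) gives (a).

Call $(I,\xi)$ a top if $\xi$ is a nonempty sum of at most $m$ elements of $\Xi_I$,
and $I$ is maximal with this property. The tops have total length at most
$\sigma^{-C}\|f\|_2^2$. Below each top, stop the martingale $c_J(\xi)$ every time it
has moved by more than $\sigma^B/2$ since the previous stop. By orthogonality the
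stopping intervals have total length $O(\sigma^{-2B}|I|)$. Let $\LL$ consist of $0$
and of those $k$ for which $I_k(x)$ is the parent of a stopping interval. Then (b)
holds. By Chebyshev's inequality, the bound on $|\LL|$ holds after enlarging
$X_\sigma$.

For (c), let $u(z)=(\sigma^2+|z|^2)^{1/2}$ and $n(z)=(\sigma,z)/u(z)\in\R^3$. Then
$\chi_\sigma(z)/\sigma$ is a fixed Lipschitz function of $n(z)$, and
$$u(z')-u(z)-\nabla u(z)\cdot(z'-z)=\tfrac12u(z')|n(z')-n(z)|^2
\gtrsim\sigma^{-1}|\chi_\sigma(z')-\chi_\sigma(z)|^2.$$
Hence Lemma \ref{JN}, with $b=C\sigma$, applies to the squared increments of
$\chi_\sigma(c_J(\xi))$ along any sequence of stopping times.

The elements $l_1>l_2>\dots$ of $\LL$ are stopping times. Apply the last remark below
each top, to each of the $O_B(\log(1/\sigma))$ subsequences $(l_{i2^s})_i$. After
enlarging $X_\sigma$ once more, we have
\begin{equation}\label{squares}
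\sum_i|\widehat{K^\sigma_{l_{(i+1)2^s}}}(\theta)-
\widehat{K^\sigma_{l_{i2^s}}}(\theta)|^2\lesssim_B\sigma\log(1/\sigma)
\end{equation}
whenever $\theta\in\Theta_k$ and the sum is restricted to scales at most $k$.

For an arbitrary $\theta$, let $k$ be the largest scale with
$\widehat{K_k^\sigma}(\theta)\ne0$, if there is one, and take $\theta'$ from (a). For
$l\le k$ we have
$$|\widehat{K_l^\sigma}(\theta)-\widehat{K_l^\sigma}(\theta')|
\lesssim\min(\sigma,\sigma^{-C}2^{l-k}).$$
So \eqref{squares} holds for all $\theta$, with no restriction on the scales.
Plancherel's theorem and the Rademacher-Menshov argument give (c).
\end{proof}

\begin{lemma}\label{stable}
If $B$ is large enough, the following holds for $x\notin X_\sigma$. Let
$1\le n\le m$, and let each of $K^1,\dots,K^n$ be one of the families $K^\sigma$ or
$\nu^{\sigma'}$ with $\sigma'\ge\sigma$. Let $K^0$ be one of these families, or $\mu$.

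(i) $|K_k^1|\le\sigma^{-C}\omega_k$, and
$|\tilde K_l^0*K_k^1|\le\sigma^{-C}\omega_k$ for $l\le k$.

(ii) If $k_1,\dots,k_n\ge k+B\log_2(1/\sigma)$, then
$$\Big|(\tilde K_k^0-\tilde K_{k^\flat}^0)*\prod_{i=1}^n(K_{k_i}^i*g_i)\Big|
\le\sigma^2\prod_{i=1}^n\omega_{k_i}*|g_i|.$$
\end{lemma}

\begin{proof}
By (a), the multipliers in (i) are supported in a set of measure at most
$\sigma^{-C}\prod_j2^{-jk}$. Up to order $3d$, their derivatives with respect to the
variables $2^{jk}\theta_j$ are at most $\sigma^{-C}$. Integration by parts gives (i).

The expression in (ii) is a multilinear multiplier operator, with symbol
$$\overline{(\widehat{K_k^0}-\widehat{K^0_{k^\flat}})}(\theta^1+\dots+\theta^n)
\prod_{i=1}^n\widehat{K^i_{k_i}}(\theta^i).$$
On the support of the product, each $\theta^i$ is within $\sigma^{B-C}$ of
$\Theta_{k_i}\subseteq\Theta_k$ in the distance $\|\cdot\|_k$. By (b), the first
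factor is at most $\sigma^{B-C}$ there. Each of its derivatives with respect to a
variable $2^{jk_i}\theta_j^i$ gains a factor $2^{k-k_i}\le\sigma^B$. The same
integration by parts bounds the kernel by $\sigma^{B-C}\prod_i\omega_{k_i}$, with $C$
independent of $B$.
\end{proof}

We fix such an integer $B$. Put $N_\sigma=B\log_2(1/\sigma)$ and
$X_\sigma^*=\bigcup_{\sigma'\le\sigma}X_{\sigma'}$, so that
$|X_\sigma^*|\lesssim\sigma\|f\|_2^2$.

\subsection{An estimate for the small coefficients}

\begin{proposition}\label{small}
If $x\notin X_\sigma^*$ and $|h_k|\le1_{E_k}$, then
$$\|\sup_l|\sum_{k>l}(\mu_k-\nu_k^\sigma)*h_k|\|_2\lesssim\sigma^{1/4}|E|^{1/2}.$$
\end{proposition}

\begin{proof}
We have $\mu-\nu^\sigma=\sum_{\sigma'<\sigma}K^{\sigma'}$. By Lemmas \ref{partial}
and \ref{stable}(i), it is enough to prove that $\|K^\sigma\|\lesssim\sigma^{1/3}$ for
$x\notin X_\sigma$. Let $a<\infty$ be the norm of the family $K^\sigma$ restricted to
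one residue class of scales modulo $N_\sigma$. Put $D_k=K^\sigma_k*h_k$ and
$D_k^\flat=K^\sigma_{k^\flat}*h_k$. Since $\|D_k\|_2\le2\sigma|E_k|^{1/2}$, Lemma
\ref{stable}(ii) and \eqref{W} give
$$\|\sum_kD_k\|_2^2\lesssim\sigma^2|E|+|\sum_{k<k'}\langle D_k^\flat,D_{k'}\rangle|.$$

Consider first the pairs with $k^\flat<k'^\flat$. By bisecting $\LL$ repeatedly, split
them into $O(\log(1/\sigma))$ collections of product sets, where the product sets in
one collection involve disjoint sets of scales. Apply the dual of Proposition
\ref{frequencies}(c) to the first factor, and the definition of $a$ to the second. By
Cauchy-Schwarz these pairs contribute $O(a\sigma^{1/2}\log^3(1/\sigma)|E|)$.

The pairs with $k^\flat=k'^\flat=l$ contribute
$$\sum_{k:\,k^\flat=l}\Big\langle h_k,\sum_{k'>k:\ k'^\flat=l}
\tilde K_l^\sigma*K_{k'}^\sigma*h_{k'}\Big\rangle.$$
The family $(\tilde K_l^\sigma*K_{k'}^\sigma)_{k'}$ has norm at most $2\sigma a$. By
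Lemmas \ref{partial} and \ref{stable}(i), the sum over $l$ of these terms is
$O((a\sigma\log(1/\sigma)+\sigma^2)|E|)$.

Altogether $a^2\lesssim\sigma^2+a\sigma^{1/2}\log^3(1/\sigma)$. Summing over the
residue classes we get $\|K^\sigma\|\lesssim\sigma^{1/2}\log^4(1/\sigma)$.
\end{proof}

\subsection{An oscillation estimate}

The next proof uses almost orthogonality between distant blocks of scales, in the
spirit of the appendix to \cite{Bo}.

\begin{proposition}\label{oscillation}
For each $\sigma\le1/2$ there is an integer $J=J(\sigma)$ such that, for
$x\notin X_\sigma^*$, all $k_1<\dots<k_{J+1}$, all finite $E\subset\Z^d$ and all $g$,
$$\frac1J\sum_{i=1}^J\sum_{y\in E}\ \max_{k_i\le k\le k_{i+1}}
|T_kg(y)-T_{k_i}g(y)|\le C\sigma^{1/4}|E|^{1/2}\|g\|_2.$$
\end{proposition}

\begin{proof}
After linearizing, the $i$-th term is the pairing of $g$ with
$$\sum_{k_i\le k\le k_{i+1}}(\mu_k-\mu_{k_i})*h_{i,k}.$$
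For each $i$, the functions $h_{i,k}$ are bounded by $1$ and have disjoint supports in
$E$. By Proposition \ref{small} we may replace $\mu$ by $\nu^\sigma$. Call the
resulting function $D^i$. Lemma \ref{stable}(i) and \eqref{W} give
$\|D^i\|_2\le\sigma^{-C}|E|^{1/2}$.

For all but $|\LL|$ indices $i$, the scale $k^\flat$ is constant on $[k_i,k_{i+1}]$.
For such $i$ and for $i'>i+N_\sigma$, Lemma \ref{stable}(ii) gives
$|\langle D^i,D^{i'}\rangle|\lesssim\sigma^2|E|$. Hence
$$\Big\|\frac1J\sum_iD^i\Big\|_2^2\lesssim
\Big(\sigma^2+\sigma^{-C}\frac{|\LL|+N_\sigma}J\Big)|E|,$$
and it suffices to take $J$ large.
\end{proof}

\section{Main argument}\label{last}

\subsection{Proof of Theorem \ref{main}}

By monotone convergence we may keep the restriction $k\le k_{\max}$. Choose $m\ge3$
so that $m'=m/(m-1)<q$. Let $f=1_F$, with $F$ finite. We will show that for each
small $\epsilon>0$, and all sufficiently small dyadic $\delta$,
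\begin{equation}\label{goal}
|\{x:{\bf R}_q1_F(x)>C_\epsilon\delta^{1-7\epsilon}\}|\lesssim_\epsilon|F|/\delta.
\end{equation}
Since ${\bf R}_q1_F\lesssim1$ by Theorem \ref{bourgain}, this says that the sublinear
operator ${\bf R}_q$ has restricted weak type $(p,p)$ for each $p>1$. Interpolation
then proves the theorem.

Let $\sigma_0=\delta$ and $\sigma_j=\sigma_{j-1}^{C_0}$, where $C_0$ is a large integer
depending only on $d$ and $m$. Put $\sigma=\sigma_{m-1}$, and let $\LL$ and $k^\flat$
refer to this $\sigma$. Then $|\LL|\le\delta^{-A_0}$ for some $A_0=A_0(d,m)$. Fix
$1<s<m'$ and an integer $A\ge A_0$ with $A(s-1)\ge A_0+s$. Take $x$ outside
$X_\delta^*$ and outside the exceptional set of Theorem \ref{fewscales}. In particular
each $\mu_k$ has mass at most $\delta$.

We first estimate $T^*g=\sup_{l\in\LL}|T_lg|$. The set $E=\{T^*1_{G_0}>\lambda\}$ is
empty if $\lambda\ge\delta$. If $\lambda\ge C\delta^A$, Theorem \ref{fewscales} gives
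$\lambda|E|\lesssim\delta^{1-6\epsilon}|G_0|$. For smaller $\lambda$ we use the trivial
bound $\lambda|E|\le\delta^{-A_0}|G_0|$. In all cases
$\lambda^s|E|\lesssim\delta^{s-6\epsilon}|G_0|$. Interpolating with the bound $\delta$
on $\ell^\infty$, we get
\begin{equation}\label{onL}
\|T^*g\|_{m'}\lesssim\delta^{1-6\epsilon}\|g\|_{m'}.
\end{equation}

To pass to all scales we adapt the positivity argument of Bourgain
\cite[Section 7]{Bo}. Restrict $k$ to one residue class modulo $N_\sigma$. Given
$(E_k)$, put $D_k=\mu_k*1_{E_k}$, $D=\sum_kD_k$ and $D_{>k}=\sum_{k'>k}D_{k'}$. Since
$D^m\le m\sum_kD_k(D_k+D_{>k})^{m-1}$, we have
\begin{equation}\label{moment}
\|D\|_m^m\lesssim\delta^m|E|+\sum_k\langle1_{E_k},T_k(D_{>k}^{m-1})\rangle.
\end{equation}
We claim that replacing $T_k$ by $T_{k^\flat}$ changes the last sum by
$O(\delta^m|E|)$.

Define $D^j_{>k}$ like $D_{>k}$, with $\nu^{\sigma_j}$ in place of $\mu$, and put
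$\Phi_k=\prod_{j=1}^{m-1}D^j_{>k}$. By Lemma \ref{stable}(i) we have
$|D^j_{>k}|\le\sigma_j^{-C}W$. Changing one factor at a time, we find
$$\sup_k|D_{>k}^{m-1}-\Phi_k|\le\Delta:=\sum_{j=1}^{m-1}\sigma_{j-1}^{-C}\,
W^{j-1}D^{m-1-j}\,\sup_k|D_{>k}-D^j_{>k}|.$$
The dual of Theorem \ref{bourgain} shows that $D$ satisfies the same bounds \eqref{W}
as $W$. So H\"older's inequality and Proposition \ref{small} give
$$\|\Delta\|_{4/3}\lesssim\sum_j\sigma_{j-1}^{-C}\sigma_j^{1/4}|E|^{3/4}
\lesssim\delta^m|E|^{3/4},$$
if $C_0$ is large. By Lemma \ref{stable}(ii),
$|(T_k-T_{k^\flat})\Phi_k|\le\sigma^2W^{m-1}$. The change in the sum is therefore at
most a constant times
$$\langle1_E,M_\gamma\Delta+\sigma^2W^{m-1}\rangle\lesssim\delta^m|E|,$$
as claimed.

By positivity, $T_{k^\flat}(D_{>k}^{m-1})\le T^*(D^{m-1})$. Hence \eqref{moment} and
\eqref{onL} give
$$\|D\|_m^m\lesssim\delta^m|E|+\delta^{1-6\epsilon}|E|^{1/m}\|D\|_m^{m-1},$$
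and so $\|D\|_m\lesssim\delta^{1-6\epsilon}|E|^{1/m}$. Sum over the
$O(\log(1/\delta))$ residue classes. By duality, $\sup_k|T_k|$ has weak type
$(m',m')$ with constant $O_\epsilon(\delta^{1-7\epsilon})$. Interpolation with
$\ell^\infty$ gives the same bound on $\ell^q$. This proves \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{ergodic}}

Let $d$ bound the degrees of the polynomials. After absorbing the constant terms into
$g$, we can write $S_1^{P_1(n)}\cdots S_r^{P_r(n)}=S^{\gamma(n)}$ for a measure
preserving action $S$ of $\Z^d$. It suffices to find $X_0$ for each $d$ and each
rational $q>1$ separately. We may assume that $p<\infty$ and $f\ge0$.

Let $\zeta\in\{0,1\}^{\mathbb N}$ be a sequence of independent fair bits, and put
$$J_k(\zeta)=[0,2^k)-\sum_{i<k}\zeta_i2^i.$$
If $\zeta$ begins with the binary digits of $u\in[0,2^{k_{\max}})$, then
$J_k(\zeta)=I_k(u)-u$ for $k\le k_{\max}$. So, by applying our results to the
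sequences $f(\tau^ux)1_{[0,2^{k_{\max}})}(u)$, integrating in $x$ and letting
$k_{\max}\to\infty$, we obtain results for the operators
$$T_k^{x,\zeta}g=\E_{n\in J_k(\zeta)}f(\tau^nx)\,g(\cdot+\gamma(n)).$$

First, Theorem \ref{main} shows that the $\ell^q$ norm of $\sup_k|T^{x,\zeta}_k|$ has
$L^p$ norm $O(\|f\|_p)$ as a function of $(x,\zeta)$. Let $f^*(x)$ be its average in
$\zeta$. If $2N\le2^k<4N$, then $[1,N]\subset J_k(\zeta)$ with probability at least
$1/2$. So Calder\'on's transference from $\Z^d$ to $Y$ gives, for every action $S$,
\begin{equation}\label{ergmax}
\Big\|\sup_N\Big|\frac1N\sum_{n=1}^Nf(\tau^nx)\,g\circ S^{\gamma(n)}\Big|
\Big\|_{L^q(Y)}\le8f^*(x)\|g\|_q,\qquad\|f^*\|_p\lesssim\|f\|_p.
\end{equation}
Choose bounded $0\le f_j\le f$ with $\sum_j\|f-f_j\|_p<\infty$. Then
$(f-f_j)^*\to0$ almost everywhere. By \eqref{ergmax} it remains to prove the theorem
when $0\le f\le1$ and $|g|\le1$.

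Call $(x,\zeta)$ $\sigma$-good if the operators $T_k^{x,\zeta}$ satisfy the
inequality of Proposition \ref{oscillation}, for all choices of scales. This is a
countable family of measurable conditions, and the good pairs have measure
$1-O(\sigma)$. So almost every pair is $\sigma$-good for arbitrarily small $\sigma$.
Fix such a pair, and let $T_k$ now denote the corresponding averages on $Y$. Transferring
the inequality, with $E$ a large cube, we get
$$\frac1J\sum_{i=1}^J\|\max_{k_i\le k\le k_{i+1}}|T_kg-T_{k_i}g|\|_{L^1(Y)}
\lesssim\sigma^{1/4},\qquad J=J(\sigma).$$
If $T_kg$ diverged on a set of positive measure, we could choose $k_1<k_2<\dots$ so
that all these norms exceed a fixed positive number. This is impossible for small
$\sigma$.

Let $X_0$ be the set of those $x$ for which almost every $\zeta$ gives such a pair. It
has full measure and does not depend on $Y$. Fix $x\in X_0$, the action $S$ and $g$.
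By Fubini's theorem, for almost every $y$ the sequence
$a(n)=f(\tau^nx)g(S^{\gamma(n)}y)$ has the property that $\E_{J_k(\zeta)}a$ converges
for almost every $\zeta$. We finish by showing that this forces $\E_{[1,N]}a$ to
converge.

Changing finitely many bits of $\zeta$ moves the intervals $J_k(\zeta)$ by a bounded
amount. So the limit is almost surely constant, and we subtract this constant from
$a$. The functions $s_k(t)=\int_0^ta(\lfloor2^ku\rfloor)\,du$ are uniformly Lipschitz.
Let $s$ be a locally uniform limit of a subsequence. Since
$\E_\zeta|\E_{J_k(\zeta)}a|\to0$, we have
$$s(t)=s(t-2^i)\qquad\text{for }i\in\Z,\ 0\le t\le2^i.$$
For such $t$, using this twice gives $s(t+2^i)=s(t-2^i)=s(t)$. Removing the binary
digits one at a time, we see that $s$ vanishes at all positive dyadic rationals, and
hence on $[0,\infty)$. Therefore $s_k\to0$ uniformly on $[1,2]$, which means that
$\E_{[1,N]}a\to0$. Thus the averages \eqref{averages} converge. \qed

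\end{document}
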